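\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\title{Sharp thresholds for asymmetric Ramsey properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

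\begin{document}

\begin{abstract}
We show that the Kohayakawa--Kreuter threshold for the property $G(n,p)\to(F_1,\dotsc,F_r)$ is sharp, under a weak balancedness condition on the densest graph and no further condition on the others. The condition holds automatically when the two largest $2$-densities are equal. In particular, the symmetric Ramsey property has a sharp threshold for every graph that contains a cycle and every number of colours.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_1,\dotsc,F_r$ be nonempty graphs. Call a colouring of the edges of a graph $G$ with the colours $[r]:=\{1,\dotsc,r\}$ \emph{proper} if, for each $i$, the $i$th colour class is $F_i$-free, and write
\[
  G\to(F_1,\dotsc,F_r)
\]
if no proper colouring exists. This paper is about how abruptly the binomial random graph $G(n,p)$ acquires this property as $p$ grows.

The order of magnitude of the threshold is known. For a graph $J$ with an edge, put $d_2(J):=(e_J-1)/(v_J-2)$ if $v_J\ge3$, and put $d_2(K_2):=1/2$. Let $m_2(F)$ be the maximum of $d_2(J)$ over all nonempty $J\subseteq F$, so that $m_2(F)>1$ exactly when $F$ contains a cycle. If $m_2(F_1)\ge m_2(F_2)$, let
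\begin{equation}\label{eq:density}
  m_2(F_1,F_2):=\max\left\{\frac{e_J}{v_J-2+1/m_2(F_2)} : J\subseteq F_1,\ e_J\ge1\right\}.
\end{equation}
The following statement was proved by R\"odl and Ruci\'nski~\cite{RR} in the symmetric case $F_1=\dotsb=F_r$ and conjectured in general by Kohayakawa and Kreuter~\cite{KK}.

\begin{thm}[\cite{MNS,CMSW}]\label{thm:KK}
Let $r\ge2$ and suppose that $m_2(F_1)\ge\dotsb\ge m_2(F_r)$ and $m_2(F_2)>1$. There are positive constants $c_0$ and $c_1$ such that
\[
  \lim_{n\to\infty}\Pr\big(G(n,p)\to(F_1,\dotsc,F_r)\big)=
  \begin{cases}
    0&\text{if }p\le c_0n^{-1/m_2(F_1,F_2)},\\
    1&\text{if }p\ge c_1n^{-1/m_2(F_1,F_2)}.
  \end{cases}
\]
\end{thm}

The $1$-statement is the main theorem of Mousset, Nenadov, and Samotij~\cite{MNS}. The $0$-statement was completed by Christoph, Martinsson, Steiner, and Wigderson~\cite{CMSW}, building on~\cite{BHH,KS,KSW}.

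Theorem~\ref{thm:KK} leaves a window of constant multiplicative width, and one expects the transition to take place in a window of width $1+o(1)$. In the symmetric case, Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT} proved this for the triangle and two colours, and suggested that it holds for every graph with a cycle and any number of colours. (Trees had been treated by Friedgut and Krivelevich~\cite{FK}.) Schacht and Schulenburg~\cite{SS} extended their result to strictly $2$-balanced, nearly bipartite graphs, still with two colours. The most general result that we know of is due to Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS}. It allows any number of colours and applies to strictly $2$-balanced graphs satisfying a homomorphism condition called \emph{collapsibility}, which holds for cliques and cycles but fails for the Petersen graph.

In the asymmetric case, Hancock, Hyde, and Kupperschmitt~\cite{HHK} recently obtained sharp thresholds for colourings of \emph{vertices}, under balancedness assumptions. For colourings of edges, we know of no such result, even for the pairs $(K_4,K_3)$ and $(K_3,C_4)$. We prove one under the following assumption.

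\begin{definition}\label{def:weak}
The graph $F_1$ is \emph{weakly $F_2$-balanced} if each of its edges belongs to a subgraph $J$ that attains the maximum in~\eqref{eq:density}.
\end{definition}

In the terminology of~\cite{MNS}, this says that $F_1$ is $(w,F_2)$-balanced for the constant weight function $w\equiv1$.

\begin{thm}\label{thm:main}
Let $r\ge2$ and suppose that $m_2(F_1)\ge\dotsb\ge m_2(F_r)$, that $m_2(F_2)>1$, and that $F_1$ is weakly $F_2$-balanced. There are positive constants $c_0,c_1$ and a function $c\colon\mathbb{N}\to[c_0,c_1]$ such that, for every $\eps>0$,
\[
  \lim_{n\to\infty}\Pr\big(G(n,p)\to(F_1,\dotsc,F_r)\big)=
  \begin{cases}
    0&\text{if }p\le(1-\eps)c(n)n^{-1/m_2(F_1,F_2)},\\
    1&\text{if }p\ge(1+\eps)c(n)n^{-1/m_2(F_1,F_2)}.
  \end{cases}
\]
\end{thm}

For these tuples, the large constant in the theorem of~\cite{MNS} is thus replaced by one that is optimal up to a factor of $1+o(1)$. No balancedness is required of $F_2,\dotsc,F_r$. As for $F_1$, every nonempty $J\subseteq F_1$ satisfies $e_J\le1+m_2(F_1)(v_J-2)$, and the function
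\[
  x\mapsto\frac{1+m_2(F_1)x}{x+1/m_2(F_2)}
\]
is nondecreasing on $[0,\infty)$. Hence, if $F_1$ is \emph{$2$-balanced}, that is, $d_2(F_1)=m_2(F_1)$, then $F_1$ itself attains the maximum in~\eqref{eq:density}. If $m_2(F_1)=m_2(F_2)$, then the function is constant and every single edge attains the maximum. This gives the following corollary, whose last part confirms the suggestion made in~\cite{FRRT}.

\begin{cor}
Let $r\ge2$ and suppose that $m_2(F_1)\ge\dotsb\ge m_2(F_r)$ and $m_2(F_2)>1$. The property $G(n,p)\to(F_1,\dotsc,F_r)$ has a sharp threshold in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $F_1$ is $2$-balanced, for instance a clique or a cycle;
\item $m_2(F_1)=m_2(F_2)$;
\item $F_1=\dotsb=F_r$ is an arbitrary graph containing a cycle.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} does not cover every tuple in Theorem~\ref{thm:KK}; we discuss the remaining ones in Section~\ref{sec:remarks}.

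\section{Preliminaries}

\subsection{Notation}

Fix $F_1,\dotsc,F_r$ as in Theorem~\ref{thm:main}. We may assume that they have no isolated vertices. We call $G$ \emph{Ramsey} if $G\to(F_1,\dotsc,F_r)$. Subgraphs of $K_n$ are often identified with their edge sets, and $K_X$ is the complete graph on $X\subseteq[n]$. Logarithms are natural, and $n$ tends to infinity, possibly along a subsequence. Let $m(B)$ be the maximum of $e_J/v_J$ over all subgraphs $J\subseteq B$ with a vertex, and set
\[
  a:=m_2(F_1,F_2),\qquad b:=m_2(F_2),\qquad N:=n^{2-1/b},\qquad \rho(J):=v_J-e_J/a.
\]
Note that $a\ge b>1$, so that $n=o(N)$.

By~\eqref{eq:density}, every nonempty $J\subseteq F_1$ satisfies $\rho(J)\ge2-1/b$. If equality holds, we call $J$, and every graph isomorphic to it, \emph{tight}. When $p=\Theta(n^{-1/a})$, the expected number of tight graphs in $G(n,p)$ is $\Theta(N)$. A single edge is tight if and only if $a=b$.

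To treat the cases $a=b$ and $a>b$ together, we define
\[
  (\Lambda,\Lambda'):=
  \begin{cases}
    ([r],[r])&\text{if }a=b,\\
    (\{2,\dotsc,r\},\{1\})&\text{if }a>b.
  \end{cases}
\]
The following facts are immediate from the definitions and our assumption on $F_1$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $i\in\Lambda$, then $m_2(F_i)\le b$.
\item\label{P2} If $i\in\Lambda'$, then every nonempty $J\subseteq F_i$ has $\rho(J)\ge2-1/b$, every edge of $F_i$ lies in a tight subgraph of $F_i$, and $[r]\setminus\{i\}\subseteq\Lambda$.
\end{enumerate}

\subsection{Friedgut's criterion}

\begin{thm}[{\cite[Theorem~1.2]{Fri}}]\label{thm:friedgut}
For all positive $\alpha$ and $C$, there are positive $k$ and $c$ such that the following holds. Let $\cP$ be an increasing, isomorphism-invariant property of $n$-vertex graphs and let $\pi(p):=\Pr(G(n,p)\in\cP)$. If $\alpha<\pi(p)<1-\alpha$ and $p\pi'(p)\le C$, then there is a graph $B$ with at most $k$ edges and $m(B)=e_B/v_B$ such that the expected number of copies of $B$ in $G(n,p)$ is at least $c$ and, for every fixed copy $B'$ of $B$ in $K_n$,
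\[
  \Pr\big(G(n,p)\cup B'\in\cP\big)\ge1-\alpha/2.
\]
\end{thm}

\subsection{Splitting sparse graphs}

We need two decomposition results. The first follows from the Deterministic Lemma of Kuperwasser and Samotij, on passing to strictly $2$-balanced subgraphs of the members of $\cF$. The second, due to Yancey, was conjectured in~\cite{KSW} and strengthens the decomposition theorems of~\cite{CMSW}.

\begin{thm}[\cite{KS}]\label{thm:KS}
Let $b>1$ and let $\cF$ be a finite family of graphs, each with $m_2$ at least $b$. Every graph $B$ with $m(B)\le b$ has a $2$-colouring of its edges with no monochromatic member of $\cF$.
\end{thm}

\begin{thm}[{\cite[Theorem~1.2]{Yan}}]\label{thm:yancey}
Let $a>1$. Every graph $B$ with $m(B)\le a$ is the edge-disjoint union of a forest and a graph in which every nonempty subgraph $J$ satisfies $e_J\le a(v_J-2)+1$.
\end{thm}

From now on, $\cF$ is the family of all graphs $J$ with $d_2(J)=b$ that are contained in $F_i$ for some $i\in\Lambda$.

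\begin{lemma}\label{lem:split}
The edges of every graph $B$ with $m(B)\le a$ can be partitioned into $B_1$ and $B_2$ so that $B_2$ contains no member of $\cF$, and $B_1$ contains no member of $\cF$ if $a=b$ and no tight graph if $a>b$.
\end{lemma}

\begin{proof}
If $a=b$, apply Theorem~\ref{thm:KS}. If $a>b$, let $B_2$ be the forest from Theorem~\ref{thm:yancey}. Every member of $\cF$ contains a cycle, and every tight graph $J$ has $e_J=a(v_J-2)+a/b>a(v_J-2)+1$.
\end{proof}

\subsection{Sprinkling}

The next lemma combines Janson's inequality with the deletion argument of~\cite{RR} and the disjointness bound of Erd\H{o}s and Tetali; see~\cite[Chapters~2 and~3]{JLR}.

\begin{lemma}\label{lem:sprinkle}
Let $S\sim G(n,q)$, where $q=\Theta(n^{-1/a})$. The following hold for all large $n$.
\begin{enumerate}[label=(\roman*)]
\item\label{spr:lower} For every $\gamma>0$, there is a $\beta>0$ such that, if $i\in\Lambda'$ and $A\subseteq K_n$ has at least $\gamma n^{v_{F_i}}$ copies of $F_i$, then with probability at least $1-e^{-\beta N}$ the graph $S\cap A$ contains at least $\beta N$ edge-disjoint copies of $F_i$.
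\item\label{spr:upper} For all $\beta,C>0$, there is a $\xi\in(0,1)$ such that, if $U\subseteq K_n$ has at most $\xi n^2$ edges, then with probability at least $1-e^{-CN}$ every family of edge-disjoint tight graphs in $S$, each with an edge in $U$, has fewer than $\beta N$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{spr:lower}, let $S'$ contain each edge of $S$ independently with probability $1/2$. By~\ref{P2}, we have $n^{v_J}q^{e_J}=\Omega(N)$ for every nonempty $J\subseteq F_i$. Janson's inequality thus shows that $S'\cap A$ is $F_i$-free with probability at most $e^{-cN}$, for some constant $c>0$. If a maximal family of edge-disjoint copies of $F_i$ in $S\cap A$ has fewer than $\beta N$ members, then $S'$ misses all their edges with probability at least $2^{-e_{F_i}\beta N}$, and in that case $S'\cap A$ is $F_i$-free. The probability of failure is therefore at most $2^{e_{F_i}\beta N}e^{-cN}$, which is at most $e^{-\beta N}$ for small $\beta$.

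For~\ref{spr:upper}, the expected number of tight graphs in $S$ with an edge in $U$ is at most $C'\xi N$, with $C'$ independent of $\xi$. The probability that $s:=\lceil\beta N\rceil$ of them are edge-disjoint is at most $(C'\xi N)^s/s!\le(eC'\xi/\beta)^s$, which is at most $e^{-CN}$ for small $\xi$.
\end{proof}

\section{Proof overview}

We follow the general scheme of~\cite{FRRT,FHPS,SS,FKSS}. If the threshold is coarse, then Theorem~\ref{thm:friedgut} gives a fixed graph $B$ with $m(B)\le a$ and the following property. With probability bounded away from zero, $G\sim G(n,p)$ becomes Ramsey when one copy of $B$ is added, but not when an independent random graph $S$ of density $\Theta(p)$ is added. Since $B$ is too sparse to be Ramsey, a colouring of $G$ should fail to extend to $B$ only because it forces the colours of some pairs. One would like to deduce that many copies of some $F_i$ consist of pairs forced to take colour $i$, and that $S$ contains one of them. There are three difficulties.

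First, a dense graph of forced pairs need not contain $F_i$; this is the reason for the collapsibility assumption in~\cite{FKSS}. Our observation is that, after conditioning on the edges away from a bounded set $X$, the events `$G\cup B'$ is Ramsey' for the copies $B'$ of $B$ in $K_X$ are increasing and equally likely. By Harris's inequality, they \emph{all} occur together with probability bounded away from zero. If $X$ is large, then Ramsey's theorem yields a whole clique of forced pairs in $X$.

Second, if $F_i$ is not strictly $2$-balanced, a monochromatic copy of $F_i$ may use several edges of $B$, none of which is forced by itself. In Section~\ref{sec:obstacles}, we add a small number of virtual edges to each colour class, after which this almost never happens. The first step of that argument is the hard-core container algorithm of Campos and Samotij~\cite{CS}.

Third, there are too many colourings for a union bound. As in~\cite{GNPSST,MNS}, we only keep track of the $O(N)$ edges that lie in tight graphs, but this leaves $e^{O(N)}$ colourings, against a failure probability of $e^{-\beta N}$ with $\beta$ small. In Section~\ref{sec:decoupling}, we show that revealing a small multiple of $N$ bits about a random colouring makes the lists of colours available at the pairs of a typical $X$ almost independent. We may then call a pair forced if it is very likely to be forced given these bits. This step uses the pinning technique of~\cite{Mon,RT,CKPZ}. To make it applicable, we first prove a lemma in the spirit of the sparsification lemma of~\cite{IPZ}, using a sunflower argument and the choice of an extremal set familiar from~\cite{ALWZ}.

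\section{Obstacles}\label{sec:obstacles}

Let $F$ be a nonempty graph and let $A\subseteq K_n$ be $F$-free. A pair $e\in K_n$ is \emph{addable} to $A$ if $A+e$ is $F$-free.

\begin{definition}
An \emph{obstacle} for $A$ is an inclusion-minimal set $J\subseteq K_n$ of edges such that $A\cup J$ contains a copy of $F$. It is \emph{light} if $e_J\ge2$ and $d_2(J)<b$, where $J$ is viewed as a graph without isolated vertices.
\end{definition}

By minimality, an obstacle $J$ is disjoint from $A$ and is contained in every copy of $F$ in $A\cup J$.

\begin{lemma}\label{lem:virtual}
There is a $\kappa=\kappa(F,b)>0$ such that the following holds for all large $n$. If $G_0\subseteq G_1\subseteq K_n$ and $G_1$ is $F$-free, then there is a $D\subseteq K_n$ such that $G_0\cup D$ is $F$-free and
\begin{enumerate}[label=(\roman*)]
\item\label{vir:size} $|D|\le n^{-\kappa}N$,
\item\label{vir:add} all but at most $n^{-\kappa}|G_1|$ edges of $G_1$ are addable to $G_0\cup D$, and
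\item\label{vir:light} for every $v$, the graph $G_0\cup D$ has at most $n^{v-\kappa}$ light obstacles with $v$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z:=n^{-1/b-4\kappa}$ and $\delta:=n^{-2\kappa}$, where $\kappa$ is so small that
\begin{equation}\label{eq:kappa}
  n^{v_J-2}z^{e_J-1}\ge n^{2\kappa}\qquad\text{for all $J\subseteq F$ with $e_J\ge2$ and $d_2(J)<b$}.
\end{equation}
For an $F$-free graph $A$, let $\Xi(A)$ be the probability that $A\cup G(n,z)$ is $F$-free, and note that $\Xi(A)\ge(1-z)^{\binom n2}\ge e^{-zn^2}$. Choose $A$ with $G_0\subseteq A\subseteq G_1$ to minimise $\Xi(A)(1-\delta)^{-|A|}$. Comparing $A$ with $G_0$ gives $e^{-zn^2}(1-\delta)^{-|A\setminus G_0|}\le1$, and so
\[
  |A\setminus G_0|\le zn^2/\delta=n^{-2\kappa}N.
\]
Comparing $A$ with $A+e$ gives $\Xi(A+e)\ge(1-\delta)\Xi(A)$ for every $e\in G_1$.

Let $\Gamma$ be distributed as $G(n,z)$ conditioned on its union with $A$ being $F$-free, and set $D:=(A\setminus G_0)\cup\Gamma$, so that $G_0\cup D=A\cup\Gamma$. Harris's inequality gives $\Ex|\Gamma|\le zn^2=n^{-4\kappa}N$. Each $e\in G_1$ is addable to $A\cup\Gamma$ with probability $\Xi(A+e)/\Xi(A)\ge1-n^{-2\kappa}$.

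To count the light obstacles, fix a graph $J$ as in~\eqref{eq:kappa} and a pair $e\in K_n$. Suppose that $\Gamma_0$ is a possible value of $\Gamma$ and that $J'\ni e$ is an obstacle for $A\cup\Gamma_0$ isomorphic to $J$. By the minimality of $J'$, the graph $\Gamma_1:=\Gamma_0\cup(J'-e)$ is also a possible value of $\Gamma$, and
\[
  \Pr(\Gamma=\Gamma_0)\le z^{-(e_J-1)}\,\Pr(\Gamma=\Gamma_1).
\]
Each $\Gamma_1$ arises from at most $2^{e_F}$ pairs $(\Gamma_0,J')$, because $J'$ is contained in every copy of $F$ in $A\cup\Gamma_1+e$, and $\Gamma_0=\Gamma_1\setminus(J'-e)$. Summing over $(\Gamma_0,J')$ and then over $e$, we see that the expected number of obstacles for $A\cup\Gamma$ that are isomorphic to $J$ is at most
\[
  2^{e_F}n^2z^{-(e_J-1)}\le2^{e_F}n^{v_J-2\kappa}.
\]
By Markov's inequality, $D$ satisfies \ref{vir:size}--\ref{vir:light} with probability $1-o(1)$.
\end{proof}

\section{Decoupling}\label{sec:decoupling}

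Throughout this section, $V$ is a finite set, $k$ and $r\ge2$ are integers, and $V_\tau$ is the random subset of $V$ containing each element independently with probability $\tau$. For every pair $e\in K_n$ and every $i\in[r]$, we are given a family $\cW_{e,i}$ of subsets of $V$, each of size at most $k$. The \emph{list} of $e$ under a colouring $\chi\in[r]^V$ is
\[
  Y_e(\chi):=\big\{i\in[r] : \text{there is no $W\in\cW_{e,i}$ with $W\subseteq\chi^{-1}(i)$}\big\}.
\]
Suppose that $\chi$ is random and that $z$ is a value of a random variable $Z$. For $X\subseteq[n]$, let $\Delta(X,z)$ be the total variation distance between the law of $(Y_e)_{e\in K_X}$ given $Z=z$ and the product of the marginals of this law.

\begin{prop}\label{prop:decouple}
For all $k$, $r$, $R$ and all $\theta,\zeta>0$, there is an $L$ such that the following holds for all large $n$, all $V$, and all families $\cW_{e,i}$. For every random $\chi\in[r]^V$, there is a function $Z$ of $\chi$ that takes at most $e^{\theta|V|+Ln}$ values and satisfies
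\[
  \Ex[\Delta(X,Z)]\le\zeta,
\]
where $X$ is a uniformly random $R$-element subset of $[n]$, independent of $\chi$.
\end{prop}

\subsection{Bounded dependence}

We first arrange that most lists depend on boundedly many coordinates. Minimality of sets always refers to inclusion.

\begin{lemma}\label{lem:restrict}
For all $k\ge0$ and $\tau,\zeta\in(0,1)$, there is an $M$ such that, for every family $\cW$ of subsets of $V$ of size at most $k$, with probability at least $1-\zeta$ the family $\{W\setminus V_\tau:W\in\cW\}$ has at most $M$ minimal members.
\end{lemma}

\begin{proof}
We use induction on $k$. The statement is trivial if $k=0$ or $\emptyset\in\cW$. Choose $s$ with $(1-\tau^k)^s\le\zeta$. If $\cW$ has $s$ pairwise disjoint members, then with probability at least $1-\zeta$ one of them is contained in $V_\tau$, and then $\emptyset$ is the only minimal member.

Otherwise, some set $Q$ of at most $ks$ elements meets every member of $\cW$. For $f\in Q$, let $\cW_f:=\{W-f:f\in W\in\cW\}$. By induction, applied with $\zeta/(ks)$, with probability at least $1-\zeta$ each of the families $\{W'\setminus V_\tau:W'\in\cW_f\}$ has at most $M'$ minimal members, for some constant $M'$. If $W\setminus V_\tau$ is minimal and $f\in W\cap Q$, then $(W-f)\setminus V_\tau$ is minimal in the family belonging to $f$. Hence we may take $M=ksM'$.
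\end{proof}

\begin{lemma}\label{lem:junta}
For all $k$, $r$ and all $\theta,\zeta\in(0,1)$, there is a $K$ such that $[r]^V$ can be partitioned into at most $e^{\theta|V|}$ classes with the following property. For each class, and for all but at most $\zeta\binom n2$ pairs $e$, the restriction of $Y_e$ to the class depends on at most $K$ coordinates.
\end{lemma}

\begin{proof}
Choose $\tau\in(0,1/2)$ so that $4\tau\log(er/(2\tau))\le\theta$. Let $\delta:=r^{-1/(2\tau)}$ and $\zeta':=\zeta\delta^k/2$, and let $M$ be given by Lemma~\ref{lem:restrict} for $k$, $\tau$, and $\zeta'/(3r)$.

Given $\chi$ and $T\subseteq V$, let $\cM_{e,i}$ be the family of minimal members of
\[
  \{W\setminus T : W\in\cW_{e,i},\ W\cap T\subseteq\chi^{-1}(i)\}.
\]
This family depends only on $T$ and $\chi|_T$. Call a member of $\cM_{e,i}$ \emph{active} if it is contained in $\chi^{-1}(i)$. Thus $i\in Y_e(\chi)$ if and only if no member of $\cM_{e,i}$ is active. Call $e$ \emph{crowded} if, for some $i$, more than $M$ members of $\cM_{e,i}$ are active.

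Every active member is minimal in $\{W\setminus T:W\in\cW_{e,i},\ W\subseteq\chi^{-1}(i)\}$. So if $\chi$ is fixed and $T=V_\tau$, each pair is crowded with probability at most $\zeta'/3$. By Markov's inequality, we can choose, for every $\chi$, a set $T(\chi)$ of size at most $2\tau|V|$ for which at most $\zeta'\binom n2$ pairs are crowded. Group the colourings according to $T=T(\chi)$ and $\chi|_T$.

Fix one group $\Omega$; the families $\cM_{e,i}$ are common to all its members. For $\chi\in\Omega$ and $Q\subseteq V$, let $\Omega(\chi,Q)$ be the set of members of $\Omega$ that agree with $\chi$ on $Q$. Choose $Q=Q(\chi)$ to minimise $|\Omega(\chi,Q)|\,\delta^{-|Q|}$. Comparison with the empty set gives $\delta^{-|Q|}\le|\Omega|\le r^{|V|}$, that is, $|Q|\le2\tau|V|$. Moreover,
\begin{equation}\label{eq:spread}
  |\Omega(\chi,Q\cup W)|\ge\delta^k\,|\Omega(\chi,Q)|\qquad\text{whenever }|W|\le k.
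\end{equation}
We obtain the classes by subdividing each group according to $Q$ and $\chi|_Q$. Their number is at most
\[
  \bigg(\sum_{s\le2\tau|V|}\binom{|V|}{s}r^s\bigg)^2\le\Big(\frac{er}{2\tau}\Big)^{4\tau|V|}\le e^{\theta|V|}.
\]

Fix a class. The set $\Omega':=\Omega(\chi,Q)$ is the same for all $\chi$ in it. Call a member of $\cM_{e,i}$ \emph{popular} if it is active for at least $\delta^k|\Omega'|$ colourings in $\Omega'$. By~\eqref{eq:spread}, a member that is active for some colouring in the class is popular. Hence, on the class, $Y_e$ depends only on the elements of the popular members of $\cM_{e,1},\dotsc,\cM_{e,r}$.

Suppose that some $\cM_{e,i}$ has $s>2M\delta^{-k}$ popular members. For a uniformly random colouring in $\Omega'$, the number of these that are active has mean at least $\delta^ks$, and it is at most $M$ unless $e$ is crowded. So $e$ is crowded with probability at least $\delta^k-M/s\ge\delta^k/2$. Since every colouring in $\Omega'$ has at most $\zeta'\binom n2$ crowded pairs, there are at most $2\delta^{-k}\zeta'\binom n2=\zeta\binom n2$ such pairs $e$. The lemma follows with $K=2rkM\delta^{-k}$.
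\end{proof}

\subsection{Pinning}

We write $H$ for Shannon entropy.

\begin{proof}[Proof of Proposition~\ref{prop:decouple}]
We may assume that $\theta,\zeta<1$. The variable $Z$ will reveal information about $\chi$ in three rounds, and we condition on the outcome of each round before starting the next.

In the first round, we reveal the class of $\chi$ in the partition given by Lemma~\ref{lem:junta} for $\theta/2$ and $\zeta/R^2$. The set $X$ contains one of the exceptional pairs with probability at most $\zeta/2$. We may therefore replace the lists of these pairs by constants, provided that we prove the bound with $\zeta/2$ in place of $\zeta$. Each $Y_e$ is now a function of $\chi|_{I_e}$, for a set $I_e\subseteq V$ of size at most $K$.

Choose $\tau\in(0,1)$ with $2\tau\log r\le\theta/2$, and then choose $\lambda>0$ so small that
\[
  \sigma:=\big(KR^4\lambda\,\tau^{-KR^2}\big)^{1/2}
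\]
satisfies $R^2r\sigma\le\zeta^2/2$. Call $f\in V$ \emph{heavy} if there is a vertex $x$ such that $f\in I_{xy}$ for more than $\lambda n$ vertices $y$. There are at most $Kn/\lambda$ heavy elements. In the second round, we reveal their colours and then remove them from all the sets $I_e$.

In the third round, we reveal $\chi|_T$ for a set $T$ that we now find. Fix a pair $e$, let $X$ be a uniformly random $R$-element set containing $e$, and let
\[
  I=I(X,e):=\bigcup_{e'\in K_X-e}I_{e'}.
\]
Each pair $e'\ne e$ has an endpoint outside $e$. Given the other endpoint, this one is uniformly distributed on at least $n-3\ge n/2$ vertices. As no heavy elements remain, $\Pr(f\in I)\le R^2\lambda$ for every $f\in V$. Also $|I|\le KR^2$, so an independent copy $I'$ of $I$ satisfies $\Pr(I\cap I'\ne\emptyset)\le KR^4\lambda$.

Let $T=V_\tau$ be independent of $X$. The density of the law of $T\cup I$ with respect to the law of $T$ is $\phi(T):=\Ex_I\big[\tau^{-|I|}\mathbf 1[I\subseteq T]\big]$. We have $\Ex[\phi]=1$ and
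\[
  \Ex[\phi^2]=\Ex\big[\tau^{-|I\cap I'|}\big]\le1+\sigma^2,
\]
and hence $\Ex|\phi-1|\le\sigma$. The function $h_e(T):=H(Y_e\mid\chi|_T)$ takes values in $[0,r]$, so
\begin{equation}\label{eq:plant}
  \Ex\big[h_e(T)-h_e(T\cup I)\big]=\Ex\big[h_e(T)(1-\phi(T))\big]\le r\sigma.
\end{equation}

For fixed $X$ and $T$, let
\[
  \Phi(X,T):=\sum_{e\in K_X}H(Y_e\mid\chi|_T)-H\big((Y_e)_{e\in K_X}\mid\chi|_T\big)\ge0.
\]
This is the average, over $\chi|_T$, of the Kullback--Leibler divergence of the conditional law of $(Y_e)_{e\in K_X}$ from the product of its marginals. The lists of the pairs in $K_X-e$ are determined by $\chi|_{I(X,e)}$, so the chain rule gives
\[
  \Phi(X,T)\le\sum_{e\in K_X}\big(h_e(T)-h_e(T\cup I(X,e))\big).
\]
By~\eqref{eq:plant}, we have $\Ex[\Phi(X,V_\tau)]\le R^2r\sigma/2$ for a uniformly random $X$. Since $|V_\tau|\le2\tau|V|$ with probability at least $1/2$, there is a set $T$ of size at most $2\tau|V|$ with $\Ex_X[\Phi(X,T)]\le R^2r\sigma$. For this $T$, the inequalities of Pinsker and Jensen give $\Ex[\Delta(X,Z)]\le(R^2r\sigma/2)^{1/2}\le\zeta/2$.

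Finally, $Z$ takes at most $e^{\theta|V|/2}\cdot r^{Kn/\lambda}\cdot r^{2\tau|V|}\le e^{\theta|V|+Ln}$ values, where $L:=(K/\lambda)\log r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Given a graph $B$, call a set $X\subseteq[n]$ \emph{critical} for $G\subseteq K_n$ if $G\cup B'$ is Ramsey for every copy $B'$ of $B$ in $K_X$. The main step is the following proposition.

\begin{prop}\label{prop:key}
For every nonempty graph $B$ with $m(B)\le a$, there is an $R\ge v_B$ such that the following holds. Suppose that $p,q=\Theta(n^{-1/a})$, and let $G\sim G(n,p)$, $S\sim G(n,q)$, and a uniformly random $R$-element set $X\subseteq[n]$ be independent. Then
\[
  \Pr\big(\text{$G\cup S$ is not Ramsey and $X$ is critical for $G$}\big)\to0.
\]
\end{prop}

\subsection{Deduction of the theorem}

Let $\pi(p)$ be the probability that $G(n,p)$ is Ramsey. For large $n$, define $\hat p$ by $\pi(\hat p)=1/2$ and set $c(n):=\hat p\,n^{1/a}$. Theorem~\ref{thm:KK} shows that $c_0\le c(n)\le c_1$.

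Suppose that the conclusion of Theorem~\ref{thm:main} fails. Then there are $\alpha,\eps>0$ and, for infinitely many $n$, some $p_0=\Theta(n^{-1/a})$ such that $\alpha<\pi<1-\alpha$ on the interval $[p_0,(1+\eps)p_0]$. By the mean value theorem, there are $p$ in the first third of this interval and $p^+$ in its last third such that $p\pi'(p)$ and $p^+\pi'(p^+)$ are both at most $3(1+\eps)/\eps$.

Apply Theorem~\ref{thm:friedgut} at $p$. We may discard any isolated vertices of the resulting graph $B$ and pass to a subsequence along which it is fixed. It is nonempty because $\pi(p)<1-\alpha$. Since $n^{v_B}p^{e_B}=\Omega(1)$, we have $m(B)=e_B/v_B\le a$. Let $R$ be given by Proposition~\ref{prop:key}, and define $q=\Theta(n^{-1/a})$ by $1-p^+=(1-p)(1-q)$. Then $G^+:=G\cup S$ is distributed as $G(n,p^+)$. By symmetry, we may regard $X$ as fixed. Let $B'_1,\dotsc,B'_\ell$ be the copies of $B$ in $K_X$.

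Condition on the graphs $G-X$ and $S-X$. Let $u$ be the conditional probability that $G\cup B'_1$ is Ramsey, and let $w$ be the conditional probability that $G^+$ is Ramsey. Then
\[
  \Ex[u-w]\ge(1-\alpha/2)-(1-\alpha)=\alpha/2.
\]
The events `$G\cup B'_j$ is Ramsey' are increasing in the edges of $G$ that meet $X$. They all have conditional probability $u$, since permutations of $X$ preserve the conditional distribution. By Harris's inequality, $X$ is critical with conditional probability at least $u^\ell$.

Next, whether $G^+$ is Ramsey hardly depends on the edges that meet $X$. Indeed, by the Margulis--Russo formula and symmetry, each pair is pivotal for this event with probability $\pi'(p^+)/\binom n2$. The Efron--Stein inequality, applied conditionally to the at most $Rn$ pairs that meet $X$, gives
\[
  \Ex\big|\mathbf 1[G^+\text{ is Ramsey}]-w\big|=2\,\Ex[w(1-w)]\le\frac{2Rn\cdot p^+\pi'(p^+)}{\binom n2}=o(1).
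\]
Using Jensen's inequality and $(1-w)u\ge u-w$, we conclude that
\[
\begin{split}
  \Pr\big(\text{$G^+$ is not Ramsey and $X$ is critical}\big)&\ge\Ex\big[(1-w)u^\ell\big]-o(1)\\
  &\ge\big(\Ex[(1-w)u]\big)^\ell-o(1)\ge(\alpha/2)^\ell-o(1).
\end{split}
\]
This contradicts Proposition~\ref{prop:key}.\qed

\subsection{Proof of Proposition~\ref{prop:key}}

Let $t:=\max\{v_B,v_{F_1},\dotsc,v_{F_r}\}$ and let $R$ be the $2^r$-colour Ramsey number of $K_t$. Suppose for a contradiction that, for some $\alpha>0$ and infinitely many $n$, the probability in the proposition is at least $8\alpha$.

\medskip\noindent
\textbf{Step 1: Fixing $G$.}
For a graph $\Gamma$, let $\Gamma^*$ be the set of its edges that lie in a tight subgraph of $\Gamma$. By Markov's inequality, there is a constant $C$ such that each of the events $|G^*|>CN$ and $|S^*|>CN$ has probability at most $\alpha$.

Call an $R$-element set $X$ \emph{clean} if it spans no edge of $G$ and, for every tight graph $J\subseteq G\cup K_X$ with an edge in $K_X$, the subgraph $J[X]$ induced by $V(J)\cap X$ is tight. If $J[X]$ has an edge and is not tight, then $\rho(J[X])>\rho(J)$, and the expected number of such graphs $J$ of any given type is $O(n^{\rho(J)-\rho(J[X])})=o(1)$. So a fixed set is clean with probability $1-o(1)$. Consequently, with probability $1-o(1)$, at most $\alpha\binom nR$ sets are not clean.

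Given $G$, the two events in the proposition are independent. With probability at least $4\alpha$, the product of their conditional probabilities is at least $4\alpha$, and then so is each factor. We may therefore fix a graph $G$ such that
\begin{itemize}
\item the set $V:=G^*$ has at most $CN$ elements,
\item at least $3\alpha\binom nR$ sets of size $R$ are both critical and clean, and
\item the event $\cE$ that $G\cup S$ is not Ramsey and $|S^*|\le CN$ has probability at least $3\alpha$.
\end{itemize}
We write $\Pr_\cE$ and $\Ex_\cE$ for probability and expectation when $S$ is conditioned on $\cE$.

We now choose the remaining constants. Let $\gamma:=\alpha/(rR^t)$, and let $\beta$ be given by Lemma~\ref{lem:sprinkle}\ref{spr:lower}. Let $\xi$ be given by Lemma~\ref{lem:sprinkle}\ref{spr:upper} for $\beta/2$ and $C\log r+2$. Set
\[
  \eta:=\frac{\xi}{2r},\qquad\zeta:=\frac{\alpha\eta^{e_B}}{20},\qquad\theta:=\frac{\beta}{4C}.
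\]

\medskip\noindent
\textbf{Step 2: States and forced pairs.}
For each $S\in\cE$, fix a proper colouring $\psi$ of $G\cup S$ and let $\chi:=\psi|_V$. By~\ref{P2}, every copy of $F_1$ in $G$ lies in $V$. Hence $\chi$ extends to a proper colouring of $G$ in which all edges outside $V$ have colour $1$. (If $a=b$, there are no such edges.) For each $i\in\Lambda$, let $D_i$ be given by Lemma~\ref{lem:virtual} for
\[
  F=F_i,\qquad G_0=\chi^{-1}(i),\qquad G_1=\psi^{-1}(i)\cap(V\cup S^*),
\]
and put $C_i:=\chi^{-1}(i)\cup D_i$. Addability and obstacles for $C_i$ always refer to $F_i$.

Let $D:=(D_i)_{i\in\Lambda}$ and call $\omega:=(\chi,D)$ the \emph{state} of $S$. By Lemma~\ref{lem:virtual}\ref{vir:size}, there are $e^{o(N)}$ possible values of $D$, and thus at most $e^{(C\log r+1)N}$ states. Define
\[
  Y_e(\omega):=\{i\in\Lambda : e\text{ is addable to }C_i\}\cup([r]\setminus\Lambda).
\]
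Lemma~\ref{lem:virtual}\ref{vir:add} implies that
\begin{equation}\label{eq:most}
  \psi(e)\in Y_e(\omega)\qquad\text{for all but $o(N)$ edges $e\in S^*$}.
\end{equation}
Call $X$ \emph{obstructed} if $K_X$ contains a light obstacle for some $C_i$. By Lemma~\ref{lem:virtual}\ref{vir:light}, in every state only $o(n^R)$ sets of size $R$ are obstructed. Both error terms are uniform in $S$.

For fixed $D$, the lists $Y_e$ have the form considered in Section~\ref{sec:decoupling}. Indeed, for $i\in\Lambda$, let $\cW_{e,i}$ consist of all $W\subseteq V$ such that $|W|\le e_{F_i}$ and $W\cup D_i+e$ contains $F_i$, and for $i\notin\Lambda$, let $\cW_{e,i}$ be empty. Apply Proposition~\ref{prop:decouple} to the law of $\chi$ under $\Pr_\cE$, conditioned on each value of $D$ in turn. Recording $D$ together with the resulting variable, we obtain a function $Z$ of $\omega$ such that $\Ex_\cE[\Delta(X,Z)]\le\zeta$. As $n=o(N)$, the number of values of $Z$ is at most
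\begin{equation}\label{eq:values}
  \exp\big(o(N)+\theta CN+Ln\big)\le e^{\beta N/2}.
\end{equation}

For each value $z$ of $Z$, define
\[
  P_z(e):=\big\{i\in[r] : \Pr_\cE(i\in Y_e\mid Z=z)\ge\eta\big\}
  \qquad\text{and}\qquad
  A_i(z):=\big\{e\in K_n : P_z(e)\subseteq\{i\}\big\}.
\]
We think of $A_i(z)$ as the graph of pairs forced to take colour $i$. For each state $\omega$, let
\[
  U(\omega):=\big\{e\in K_n : Y_e(\omega)\not\subseteq P_{Z(\omega)}(e)\big\}.
\]
Each pair belongs to $U(\omega)$ with probability at most $r\eta$. So $\Ex_\cE|U(\omega)|\le\xi n^2/4$ and
\begin{equation}\label{eq:U}
  \Pr_\cE\big(|U(\omega)|\le\xi n^2\big)\ge3/4.
\end{equation}

\medskip\noindent
\textbf{Step 3: Finding forced cliques.}
Call $X$ \emph{good} for $z$ if both $\Delta(X,z)$ and $\Pr_\cE(X\text{ is obstructed}\mid Z=z)$ are at most $\eta^{e_B}/3$.

\begin{claim}\label{claim:clique}
If $X$ is critical, clean, and good for $z$, then $K_X\cap A_i(z)$ contains a copy of $K_t$ for some $i\in\Lambda'$.
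\end{claim}

\begin{proof}[Proof of Claim]
By the choice of $R$, there are a set $X'\subseteq X$ of size $t$ and a set $P\subseteq[r]$ such that $P_z(e)=P$ for all $e\in K_{X'}$. If $a>b$, then $1\in P$. So it suffices to show that $|P|\le1$. Suppose that $P$ contains distinct colours $i_1$ and $i_2$, where we take $i_1=1$ if $a>b$. Place a copy $B'$ of $B$ in $K_{X'}$ and partition it into $B_1$ and $B_2$ as in Lemma~\ref{lem:split}.

Consider the event that $i_s\in Y_e$ for both $s\in\{1,2\}$ and all $e\in B_s$. Under the product of the conditional marginals, it has probability at least $\eta^{e_B}$. Since $X$ is good for $z$, there is a state in which this event holds and $X$ is not obstructed. Take the proper colouring of $G$ that belongs to this state, and give $B_1$ colour $i_1$ and $B_2$ colour $i_2$. This is well defined because $X$ spans no edge of $G$. We show that this colouring of $G\cup B'$ is proper, which contradicts the criticality of $X$.

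A monochromatic copy of $F_j$ in colour $j$ has to use an edge of $B'$, so $j=i_s$ for some $s$. Suppose first that $j\in\Lambda$. Then $C_j\cup B_s$ contains $F_j$, and so $B_s$ contains an obstacle $J$ for $C_j$. Every edge of $B_s$ is addable to $C_j$, so $e_J\ge2$. As $J$ is isomorphic to a subgraph of $F_j$, property~\ref{P1} gives $d_2(J)\le b$, and equality is excluded because $B_s$ contains no member of $\cF$. Thus $J$ is light, although $X$ is not obstructed.

Suppose now that $j\notin\Lambda$, so that $a>b$ and $j=s=1$. The copy of $F_1$ contains an edge of $B_1$, and by~\ref{P2} this edge lies in a tight subgraph $J$ of the copy. Since $X$ is clean, $J[X]$ is a tight subgraph of $B_1$, contrary to the choice of $B_1$.
\end{proof}

By Markov's inequality, a uniformly random $X$ fails to be good for $Z$ with probability at most $3\eta^{-e_B}(\zeta+o(1))\le\alpha/4$. Hence, with $\Pr_\cE$-probability at least $3/4$, at most $\alpha\binom nR$ sets are not good for $Z$. In that case, at least $2\alpha\binom nR$ sets satisfy the assumptions of Claim~\ref{claim:clique}. So for some $i\in\Lambda'$, at least $(\alpha/r)\binom nR$ sets of size $R$ contain a copy of $F_i$ in $A_i(Z)$. Writing $v=v_{F_i}$, the number of copies of $F_i$ in $A_i(Z)$ is then at least
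\[
  \frac\alpha r\binom nR\Big/\binom{n-v}{R-v}\ge\frac\alpha r\Big(\frac nR\Big)^v\ge\gamma n^v.
\]
Together with~\eqref{eq:U} and $\Pr(\cE)\ge3\alpha$, this shows that, with probability at least $3\alpha/2$,
\begin{equation}\label{eq:event}
  S\in\cE,\quad|U(\omega)|\le\xi n^2,\quad\text{and $A_i(Z)$ has at least $\gamma n^{v_{F_i}}$ copies of $F_i$ for some $i\in\Lambda'$}.
\end{equation}

\medskip\noindent
\textbf{Step 4: The union bound.}
The maps $z\mapsto A_i(z)$ and $\omega\mapsto U(\omega)$ are defined in terms of the measure $\Pr_\cE$, so they do not depend on the outcome of $S$. By Lemma~\ref{lem:sprinkle}, the bound~\eqref{eq:values}, and our bound on the number of states, the unconditioned graph $S$ has the following two properties with probability at least $1-re^{-\beta N/2}-e^{-N}$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For all $z$ and $i\in\Lambda'$ such that $A_i(z)$ has at least $\gamma n^{v_{F_i}}$ copies of $F_i$, the graph $S\cap A_i(z)$ contains at least $\beta N$ edge-disjoint copies of $F_i$.
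\item\label{S2} For every state $\omega$ with $|U(\omega)|\le\xi n^2$, every family of edge-disjoint tight graphs in $S$, each with an edge in $U(\omega)$, has fewer than $\beta N/2$ members.
\end{enumerate}
For large $n$, we may thus fix an $S$ that satisfies~\eqref{eq:event}, \ref{S1}, and~\ref{S2}. Let $\psi$ and $\omega$ be its colouring and its state, and let $z:=Z(\omega)$.

For some $i\in\Lambda'$, there are at least $\beta N$ edge-disjoint copies of $F_i$ in $S\cap A_i(z)$. As $\psi$ is proper, we can select from each of them an edge $e$ with $\psi(e)\ne i$. Since $e\in A_i(z)$, we have $\psi(e)\notin P_z(e)$. By~\ref{P2}, the edge $e$ lies in a tight subgraph of its copy, and in particular $e\in S^*$. By~\eqref{eq:most}, all but $o(N)$ of the selected edges satisfy $\psi(e)\in Y_e(\omega)$ and therefore belong to $U(\omega)$. The tight subgraphs containing them are edge-disjoint, and there are at least $\beta N-o(N)$ of them. This contradicts~\ref{S2} and completes the proof.\qed

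\section{Concluding remarks}\label{sec:remarks}

The tuples in Theorem~\ref{thm:KK} that Theorem~\ref{thm:main} leaves open are those with $m_2(F_1)>m_2(F_2)$ in which some edge of $F_1$ lies in no tight subgraph. A small example is $F_1=K_4$ with a pendant edge and $F_2=K_3$. For such $F_1$, the edges outside $G^*$ cannot simply be given colour $1$, so we lose the bound $e^{O(N)}$ on the number of states. We also lose the guarantee that colour $1$ is available on $B_1$. For the $1$-statement, the analogous difficulty is overcome in~\cite{MNS} by passing to a sparser, typed subgraph of $G$. We cannot do the same, as we need proper colourings of the whole of $G$.

Like the earlier arguments based on Friedgut's criterion, ours gives no information on whether $c(n)$ converges. This is listed as an open problem in~\cite{Con} already for $F_1=F_2=K_3$ and $r=2$.

\end{document}
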